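\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,enumitem}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\id}{\mathrm{id}}

\begin{document}

\title{The mode-locking problem for circle maps with Sturmian forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Two circle homeomorphisms are composed in the order prescribed by a Sturmian
sequence of slope $\alpha$. We prove that the rotation number cannot cross a
value in $\Z+\alpha\Z$ without locking. This holds for every irrational
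$\alpha$, provided that the two maps do not commute and are either
real-analytic or $C^2$ diffeomorphisms. Consequently, the rotation number of
the Arnold family with Sturmian forcing is a devil's staircase, and all
predicted gaps in the Lee--Yang zeros of Sturmian Ising chains are open. The
proof runs the Euclidean algorithm on the pair of maps.
\end{abstract}

\maketitle

\section{Introduction and main results}

For $\alpha\in(0,1)\setminus\Q$ and $\xi\in\R$, the \emph{Sturmian sequence}
of slope $\alpha$ is
\[
\omega_n:=\lfloor (n+1)\alpha+\xi\rfloor-\lfloor n\alpha+\xi\rfloor\in\{0,1\}.
\]
Let $\HH$ be the group of increasing homeomorphisms $f:\R\to\R$ with
$f(x+1)=f(x)+1$, equipped with the uniform topology. These are the lifts of
orientation preserving circle homeomorphisms. A pair $F=(f_0,f_1)\in\HH^2$
defines the \emph{circle map with Sturmian forcing}
\begin{equation}\label{eq:system}
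x_{n+1}=f_{\omega_n}(x_n).
\end{equation}
The guiding example is the forced Arnold family
\begin{equation}\label{eq:arnold}
x_{n+1}=x_n+t+a\,\omega_n+\frac{b}{2\pi}\sin(2\pi x_n),\qquad |b|\le 1.
\end{equation}

The Sturmian subshift is uniquely ergodic. By a theorem of Herman
\cite[Sec.~5]{Her83}, the \emph{rotation number}
\[
\rho_\alpha(F):=\lim_{n\to\infty}\frac{x_n}{n}
\]
therefore exists, depends neither on $x_0$ nor on $\xi$, and is continuous in
$F$. Two further properties follow from the definition:
\begin{enumerate}[label=(ROT\arabic*),leftmargin=*]
\item\label{rot1} If $f_0\le g_0$ and $f_1\le g_1$, then
$\rho_\alpha(f_0,f_1)\le\rho_\alpha(g_0,g_1)$.
\item\label{rot2} For $m,\ell\in\Z$, we have
$\rho_\alpha(f_0-m,\,f_1-m-\ell)=\rho_\alpha(f_0,f_1)-(m+\ell\alpha)$.
\end{enumerate}
The pair $F$ is \emph{mode-locked} if $\rho_\alpha$ is constant on a
neighborhood of $F$. Along a one-parameter family, mode-locking produces
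plateaus of the rotation number. The mode-locking problem asks whether these
plateaus are dense and at which values they occur.

We call $F$ \emph{regular} if both maps are real-analytic (critical points are
allowed) or both are $C^2$ diffeomorphisms. We call it \emph{non-commuting} if
$f_0\circ f_1\ne f_1\circ f_0$. For such pairs, every element of the frequency
module $\Z+\alpha\Z$ gives a plateau.

\begin{thm}[No plateau is missing]\label{thm:main}
Let $\alpha\in(0,1)\setminus\Q$ and let $(F_t)_{t\in[t_0,t_1]}$ be a
continuous path in $\HH^2$ of regular non-commuting pairs. Let $m,\ell\in\Z$
satisfy
\[
\rho_\alpha(F_{t_0})<m+\ell\alpha<\rho_\alpha(F_{t_1}).
\]
Then there is a non-empty open interval of parameters $t$ for which $F_t$ is
mode-locked with $\rho_\alpha(F_t)=m+\ell\alpha$. For each $t$ in this
interval, we moreover have $\rho_\beta(G)=m+\ell\beta$ for all $G\in\HH^2$
close to $F_t$ and all irrational $\beta$ close to $\alpha$.
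\end{thm}

There is no arithmetic condition on $\alpha$ and no smallness condition on the
maps, and the path need not be monotone. We state two applications.

\begin{cor}[Devil's staircase]\label{cor:arnold}
Let $\alpha\in(0,1)\setminus\Q$, $a\in\R\setminus\Z$ and $0<|b|\le1$. As a
function of $t$, the rotation number of \eqref{eq:arnold} has a plateau at
every value in $\Z+\alpha\Z$. The parameters $t\in\R/\Z$ which are not
mode-locked form a Cantor set.
\end{cor}

The second application concerns the Ising chain with couplings $J_0,J_1>0$
(the inverse temperature is absorbed in them). Its partition function in the
fugacity $z$ is
\[
Z_N(z):=\sum_{\sigma\in\{\pm1\}^N}
\exp\Big(\sum_{n=1}^{N-1}J_{\omega_n}\sigma_n\sigma_{n+1}\Big)\,
z^{\#\{n\,:\,\sigma_n=-1\}}.
\]
The zeros of $Z_N$ lie on the unit circle and have a limiting distribution
\[
\nu(t):=\lim_{N\to\infty}\frac1N\,
\#\{s\in[0,t]\,:\,Z_N(e^{2\pi i s})=0\},\qquad t\in[0,1].
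\]
A \emph{gap} is an arc which carries no mass of this distribution, and the
value of $\nu$ there is its \emph{label}.

\begin{thm}[Lee--Yang gaps]\label{thm:ising}
Let $\alpha\in(0,1)\setminus\Q$ and let $J_0\ne J_1$ be positive. For every
$\ell\in\Z$, there is a gap with label $\ell\alpha \bmod 1$.
\end{thm}

We first review earlier work. We then state one more theorem, on homeomorphisms
of the line, and deduce Theorem~\ref{thm:main} from it.

\subsection{The mode-locking problem}

Without forcing, the rotation number of the Arnold family with $0<|b|\le1$ has
a plateau at every rational value \cite{Arn61}, \cite[Sec.~I.4]{MelStr93}.
Indeed, the plateau at $p/q$ could only be missing if the $q$-th iterate were
a translation. An aperiodic forcing has no such return map.

For continuous forcing by an irrational rotation, Bjerkl\"ov and J\"ager
\cite{BjeJag09} showed that plateaus occur only at values which are rationally
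related to the forcing frequency. Wang and J\"ager \cite{WanJag17} found
infinitely many plateaus for a class of families satisfying quantitative
hypotheses. Wang, Zhou and J\"ager \cite{WanZhoJag19} proved that mode-locking
is generic in the $C^0$ topology, and Zhang \cite{Zha20} extended this to more
general uniquely ergodic bases. These results do not decide whether a
prescribed plateau is present in a prescribed family.

Much more is known if the maps are projective. The transfer matrices of a
Schr\"odinger operator act on the projective line, and the plateaus are the
spectral gaps. Whether all of them are open is the dry ten Martini problem.
For Sturmian potentials, Cantor spectrum is due to S\"ut\H{o} \cite{Sut89} and
to Bellissard, Iochum, Scoppola and Testard \cite{BIST89}. Raymond
\cite{Ray95} opened all gaps for coupling larger than $4$. Damanik, Gorodetski
and Yessen \cite{DGY16} did so for the golden mean at every non-zero coupling.
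Band, Beckus and Loewy \cite{BBL24} settled all irrational slopes and all
non-zero couplings, and theirs is the closest earlier result to
Theorem~\ref{thm:main}. These works use traces and Floquet theory, which are
not available for nonlinear maps.

The gap structure of Lee--Yang zeros of aperiodic Ising chains was observed by
Baake, Grimm and Pisani \cite{BGP95} and by Barata and Goldbaum
\cite{BarGol01}. Damanik, Embree and Fillman \cite{DEF24} proved the
corresponding gap labelling theorem. For Sturmian couplings it says that all
labels lie in $\Z+\alpha\Z$. Theorem~\ref{thm:ising} is the converse.

\subsection{The Euclidean algorithm on a pair of maps}\label{subsec:euclid}

For a word $w$ over $\{0,1\}$, let $|w|$ be its length, let $|w|_1$ be its
number of ones, and set $\chi(w):=\alpha|w|-|w|_1$. The function $\chi$ is
additive under concatenation and does not vanish on non-empty words. Define
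$(u_0,v_0):=(0,1)$ and
\begin{equation}\label{eq:words}
(u_{k+1},v_{k+1}):=
\begin{cases}
(u_kv_k,\ v_k) & \text{if }\chi(u_kv_k)>0\quad(\text{a step of type I}),\\
(u_k,\ v_ku_k) & \text{if }\chi(u_kv_k)<0\quad(\text{a step of type II}).
\end{cases}
\end{equation}
Then $\chi(u_k)>0>\chi(v_k)$ for all $k$. Consecutive steps of type I lower
$\chi(u_k)$ by a fixed amount, and consecutive steps of type II raise
$\chi(v_k)$ by a fixed amount. Hence \emph{both types occur infinitely often}.
In particular, $|u_k|\to\infty$ and $|v_k|\to\infty$.

The following fact is classical. A proof is included in
Section~\ref{subsec:return}.

\begin{prop}\label{prop:tiling}
For every $\xi\in\R$ and $k\ge0$, there is an $n\ge0$ such that
$\omega_n\omega_{n+1}\ldots$ is a concatenation of copies of $u_k$ and $v_k$.
\end{prop}

Now let $f_0,f_1$ be increasing homeomorphisms of $\R$. We write compositions
as products, and inequalities between maps are meant pointwise. For
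$w=w_1\ldots w_n$, set $f_w:=f_{w_n}\cdots f_{w_1}$, and define
\[
A_k:=f_{u_k},\qquad B_k:=f_{v_k}.
\]
Thus $(A_0,B_0)=(f_0,f_1)$ and
\begin{equation}\label{eq:maps}
(A_{k+1},B_{k+1})=
\begin{cases}
(B_kA_k,\ B_k) & \text{in a step of type I},\\
(A_k,\ A_kB_k) & \text{in a step of type II}.
\end{cases}
\end{equation}

\subsection{Barriers and the proof of Theorem~\ref{thm:main}}

\begin{defn}\label{def:barrier}
A point $x\in\R$ is an \emph{upper barrier} of $(f_0,f_1)$ if $A_k(x)<x$ and
$B_k(x)<x$ for some $k\geq0$. It is a \emph{lower barrier} if $A_k(x)>x$ and
$B_k(x)>x$ for some $k\geq0$. We call $k$ the \emph{level} of the barrier.
\end{defn}

\begin{thm}\label{thm:barrier}
Let $\alpha\in(0,1)\setminus\Q$ and let $f_0,f_1$ be increasing homeomorphisms
of $\R$ with neither an upper nor a lower barrier. Denote
\[
\mathcal C:=\{x\in\R\,:\,f_0f_1(x)=f_1f_0(x)\}.
\]
\begin{enumerate}[label=(\alph*)]
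\item The set $\mathcal C$ is uncountable. In particular, $\mathcal C=\R$ if
$f_0$ and $f_1$ are real-analytic.
\item If $f_0$ and $f_1$ are $C^2$ diffeomorphisms, then $\mathcal C=\R$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Replace each pair $(f_0,f_1)$ by $(f_0-m,f_1-m-\ell)$. This changes neither
regularity nor the set $\mathcal C$. By \ref{rot2}, we may thus assume
$m=\ell=0$.

Suppose that a pair $F\in\HH^2$ has an upper barrier $x$ of level $k$. Take
$n$ from Proposition~\ref{prop:tiling} and the orbit of \eqref{eq:system} with
$x_n=x$. Both $A_k$ and $B_k$ map $(-\infty,x]$ into itself, so the orbit is
at most $x$ after each copy of $u_k$ or $v_k$. The same argument applies to
lower barriers, and we get
\begin{equation}\label{eq:sign}
\text{upper barrier}\ \Rightarrow\ \rho_\alpha(F)\le0,\qquad
\text{lower barrier}\ \Rightarrow\ \rho_\alpha(F)\ge0.
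\end{equation}

Let $U$ be the set of $t\in[t_0,t_1]$ for which $F_t$ has an upper barrier,
and let $L$ be the corresponding set for lower barriers. Barriers are defined
by strict inequalities, so $U$ and $L$ are relatively open. They cover
$[t_0,t_1]$ by Theorem~\ref{thm:barrier}. By \eqref{eq:sign}, we have
$t_0\notin L$ and $t_1\notin U$, so both sets are non-empty. Since an interval
is connected, $U\cap L$ contains a non-empty open interval.

Fix $t\in U\cap L$ and one barrier of each kind, with levels at most $k$. The
first $k$ steps in \eqref{eq:words} are decided by finitely many strict
inequalities for $\alpha$. They are therefore the same for every irrational
$\beta$ close to $\alpha$. The two points remain barriers for such $\beta$ and
all $G$ close to $F_t$. Now \eqref{eq:sign} gives $\rho_\beta(G)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:arnold}]
Here $f_0(x)=x+t+\frac b{2\pi}\sin(2\pi x)$ and $f_1=f_0+a$ are real-analytic
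homeomorphisms. If they commute, then $f_0(y+a)=f_0(y)+a$ for all $y$. This is
impossible for $b\neq0$ and $a\notin\Z$. Since
$|\rho_\alpha(F_t)-t|\le|a|+1$, Theorem~\ref{thm:main} gives a plateau at every
value in $\Z+\alpha\Z$.

Consider any open interval of parameters. If the rotation number is constant
on it, then all its points are mode-locked by \ref{rot1}. Otherwise, the
rotation number crosses a value in the dense set $\Z+\alpha\Z$, and the
interval contains a mode-locked parameter by Theorem~\ref{thm:main}. Hence the
closed set of remaining parameters is nowhere dense. It is the set where a
continuous non-constant function fails to be locally constant, so it is
non-empty and has no isolated points.
\end{proof}

\begin{rem*}
The transfer matrices of the Schr\"odinger operator with potential $V\omega_n$
have a commutator of trace $V^2+2$ at every energy. For $V\ne0$, they define a
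path of regular non-commuting pairs on the projective line. Its rotation
number is one minus the integrated density of states. Thus
Theorem~\ref{thm:main} also gives another proof of the gap opening theorem of
\cite{BBL24}.
\end{rem*}

\subsection{Scope of the result and of the method}

Theorem~\ref{thm:main} is optimal in three respects.
\begin{itemize}
\item Non-commutation cannot be dropped, since a pair of rotations is never
mode-locked.
\item The class $C^2$ cannot be replaced by $C^1$, see
Appendix~\ref{app:denjoy}.
\item The set $\Z+\alpha\Z$ cannot be enlarged. By \cite{DEF24}, the family in
Section~\ref{sec:ising} has no plateaus at other values.
\end{itemize}
A particular nonlinear family may have further plateaus at values in
$\Q+\alpha\Q$. We do not determine these, nor the Lebesgue measure of the
Cantor set in Corollary~\ref{cor:arnold}. Our proof also does not apply to
continuous quasiperiodic forcing.

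The proof of Theorem~\ref{thm:barrier} combines three classical ideas. First,
the recursion \eqref{eq:maps} preserves the commutator \cite{Nie17}. For
matrices, this gives the Fricke--Vogt invariant used in the spectral works
cited above. Second, H\"older's theorem says that a group acting freely on the
line is abelian, and one proves it by bounding a commutator by arbitrarily
small elements, see \cite{Ghy01}. We adapt that argument to a setting in which
only the maps $A_k$ and $B_k$ are known to have no fixed points. Third, two
maps commuting at one point can be glued to a circle map, as in the
renormalization theory of \cite{ORSS83}. This makes Denjoy's theorem
available.

Section~\ref{sec:tools} collects these tools, and Section~\ref{sec:proof}
contains the proof of Theorem~\ref{thm:barrier}. The Ising chain is treated in
Section~\ref{sec:ising}.

\section{Tools for proving the existence of barriers}\label{sec:tools}

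Throughout this section and the next, $f_0$ and $f_1$ are increasing
homeomorphisms of $\R$.

\subsection{The invariant commutator}

Denote
\[
K:=f_0^{-1}f_1^{-1}f_0f_1,\qquad
\mathcal F:=\{x\in\R\,:\,f_0(x)=f_1(x)=x\}.
\]
The fixed point set of $K$ is $\mathcal C$. Both $\mathcal F$ and $\mathcal C$
are closed, and $\mathcal F\subseteq\mathcal C$.

\begin{lem}\label{lem:commutator}
For every $k\ge0$, we have $A_k^{-1}B_k^{-1}A_kB_k=K$, and the set of common
fixed points of $A_k$ and $B_k$ is $\mathcal F$.
\end{lem}

\begin{proof}
The first claim follows by induction from the identities
\[
(BA)^{-1}B^{-1}(BA)B=A^{-1}B^{-1}AB=A^{-1}(AB)^{-1}A(AB).
\]
The second holds since neither step in \eqref{eq:maps} changes the group
generated by the pair.
\end{proof}

\subsection{Gluing and first returns}\label{subsec:return}

Let $\Omega$ be an open interval with $f_0(\Omega)=f_1(\Omega)=\Omega$, and
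assume
\begin{equation}\label{eq:opposite}
B_k<\id<A_k\quad\text{on }\Omega,\qquad\text{for all }k\ge0.
\end{equation}
Let $p\in\Omega\cap\mathcal C$. By Lemma~\ref{lem:commutator}, we may define
\[
e_k:=A_kB_k(p)=B_kA_k(p),\qquad I_k:=[B_k(p),A_k(p)).
\]
By \eqref{eq:opposite}, both $p$ and $e_k$ are interior points of $I_k$, and
\begin{equation}\label{eq:images}
A_k\big([B_k(p),p)\big)=[e_k,A_k(p)),\qquad
B_k\big([p,A_k(p))\big)=[B_k(p),e_k).
\end{equation}
In particular,
\[
T(x):=\begin{cases}f_0(x),& x<p,\\ f_1(x),& x\ge p,\end{cases}
\]
is a bijection of $I_0$. When the endpoints of $I_0$ are identified, $T$
becomes an orientation preserving circle homeomorphism. The \emph{itinerary}
of a piece of a $T$-orbit is the word recording which of $f_0,f_1$ is applied
at each step. The next lemma is Rauzy induction \cite{Rau79} for $T$.

\begin{lem}\label{lem:return}
For every $k\ge0$, we have $I_k\subseteq I_0$, and every forward $T$-orbit
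visits $I_k$. The itinerary of $x\in I_k$ up to its first return to $I_k$ is
$u_k$ if $x<p$, and it is $v_k$ if $x\ge p$.
\end{lem}

\begin{proof}
This is clear for $k=0$. Assume that it holds for $k$, so that the first
return map of $I_k$ is described by \eqref{eq:images}.

In a step of type I, we have $e_k=A_{k+1}(p)>p$ and
$I_{k+1}=[B_k(p),e_k)\subseteq I_k$. A point $x\ge p$ of $I_k$ first returns to
$I_k$ along $v_k$, and it lands in $I_{k+1}$. A point $x<p$ first returns
along $u_k$, and it lands in $I_k\setminus I_{k+1}$. This set lies to the
right of $p$, so the point continues along $v_k$ into $I_{k+1}$. Hence every
orbit visits $I_{k+1}$, and the return words of $I_{k+1}$ are $u_kv_k$ and
$v_k$.

In a step of type II, we have $e_k=B_{k+1}(p)<p$ and
$I_{k+1}=[e_k,A_k(p))\subseteq I_k$. Now a point $x<p$ of $I_k$ reaches
$I_{k+1}$ along $u_k$. A point $x\ge p$ reaches $I_k\setminus I_{k+1}$ along
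$v_k$. This set lies to the left of $p$, so the point continues along $u_k$
into $I_{k+1}$. The return words are $u_k$ and $v_ku_k$, as required.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:tiling}]
Take $f_0(x)=x+\alpha$, $f_1(x)=x+\alpha-1$, $\Omega=\R$ and $p=0$. Then
$f_w(x)=x+\chi(w)$, so \eqref{eq:opposite} holds. The points
\[
s_n:=n\alpha+\xi-\lfloor n\alpha+\xi\rfloor+\alpha-1\in I_0=[\alpha-1,\alpha)
\]
satisfy $s_{n+1}=s_n+\alpha-\omega_n$, and $\omega_n=1$ holds exactly when
$s_n\ge0$. They form a $T$-orbit with itinerary $\omega$, and
Lemma~\ref{lem:return} applies.
\end{proof}

We use Denjoy's theorem in the following form, which allows break points.

\begin{prop}[{\cite[Ch.~VI]{Her79}}]\label{prop:denjoy}
Let $T$ be an orientation preserving circle homeomorphism without periodic
points. Suppose that the circle is a finite union of closed arcs, on each of
which $T$ is $C^2$ with positive derivative. Then $T$ is topologically
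conjugate to an irrational rotation.
\end{prop}

\section{Proof of Theorem~\ref{thm:barrier}}\label{sec:proof}

We first show that the absence of barriers leads to \eqref{eq:opposite}.

\begin{lem}\label{lem:signs}
Suppose that $(f_0,f_1)$ has no barrier, and let $\Omega$ be a connected
component of $\R\setminus\mathcal F$. Then either $B_k<\id<A_k$ on $\Omega$
for all $k$, or $A_k<\id<B_k$ on $\Omega$ for all $k$.
\end{lem}

\begin{proof}
Let $x\in\Omega$, and suppose that $A_k(x)\le x$ and $B_k(x)\le x$ for some
$k$. By Lemma~\ref{lem:commutator}, one of these inequalities is strict.
Choose $j>k$ such that both types of steps occur between the levels $k$ and
$j$. Then each of $A_j,B_j$ is a composition of copies of $A_k$ and $B_k$ in
which both maps appear. Each factor maps $(-\infty,x]$ into itself and
$(-\infty,x)$ into itself, and at least one factor maps $(-\infty,x]$ into
$(-\infty,x)$. Hence $A_j(x)<x$ and $B_j(x)<x$, so $x$ is an upper barrier.
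This is a contradiction.

In the same way, we cannot have both $A_k(x)\ge x$ and $B_k(x)\ge x$.
Therefore,
\[
(A_k(x)-x)(B_k(x)-x)<0\qquad\text{for all }x\in\Omega,\ k\ge0.
\]
Since $\Omega$ is connected, the signs of the two factors do not depend on
$x$. They do not depend on $k$ either, because each step in \eqref{eq:maps}
leaves one of the two maps unchanged.
\end{proof}

Each component $\Omega$ of $\R\setminus\mathcal F$ is preserved by $f_0$ and
$f_1$. Conjugating both maps by $x\mapsto-x$ exchanges the two alternatives in
Lemma~\ref{lem:signs}, and it affects neither the hypotheses nor the
conclusions of Theorem~\ref{thm:barrier}. When working on one component, we
may thus assume \eqref{eq:opposite}.

We measure the size of the pair $(A_k,B_k)$ by the map
\[
D_k:=B_k^{-1}A_k.
\]
The next lemma shows that these maps shrink, while each of them still
dominates every power of the commutator.

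\begin{lem}[Commutator estimate]\label{lem:holder}
Assume \eqref{eq:opposite}. Then $D_k>\id$ on $\Omega$, and the following hold
on $\Omega$ for every $k\ge0$.
\begin{enumerate}[label=(\alph*)]
\item For all sufficiently large $j$, we have $D_j\le A_k$ and
$D_j\le B_k^{-1}$.
\item For every $N\in\N$, there is a $j$ with $D_j^N\le D_k$.
\item For every $n\in\Z$, we have $D_k^{-1}\le K^n\le D_k$.
\end{enumerate}
\end{lem}

\begin{proof}
All maps involved are increasing. Hence, deleting a factor smaller than $\id$
from a composition increases it, and deleting a factor larger than $\id$
decreases it. In particular, $D_k>A_k>\id$ and $D_k>B_k^{-1}>\id$.

(a) By \eqref{eq:maps}, we have $A_{i+1}\le A_i$ and
$B_{i+1}^{-1}\le B_i^{-1}$ for all $i$, as well as
\[
D_{i+1}=\begin{cases}
A_i & \text{in a step of type I},\\
B_i^{-1} & \text{in a step of type II}.
\end{cases}
\]
It follows that $D_{i+1}<D_i$. There is a step of type I at some level
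$i\ge k$, and so $D_j\le D_{i+1}=A_i\le A_k$ for all $j>i$. A step of type II
gives the other inequality.

(b) For $j$ as in (a), we get $D_j^2\le B_k^{-1}A_k=D_k$. By iteration, for
every $r\in\N$ there is a $j$ with $D_j^{2^r}\le D_k$. Since $D_j>\id$, it
suffices to take $2^r\ge N$.

(c) By Lemma~\ref{lem:commutator}, we have for every $j$ that
\[
K=A_j^{-1}B_j^{-1}A_jB_j,\qquad K^{-1}=B_j^{-1}A_j^{-1}B_jA_j.
\]
Deleting the factors $A_j^{-1}$ and $B_j$ yields $K\le D_j$ and
$K^{-1}\le D_j$. Thus $K^n\le D_j^{|n|}$ for every $j$, and (b) gives
$K^n\le D_k$. Applying this to $-n$ and taking inverses gives
$K^n\ge D_k^{-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:barrier}]
(a) If $\mathcal F=\R$, there is nothing to prove. Otherwise, fix a component
$\Omega$ of $\R\setminus\mathcal F$ and assume \eqref{eq:opposite}. Call an
interval $[z,D_k(z)]$ with $z\in\Omega$ and $k\ge0$ a \emph{cell}.

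Every cell meets $\mathcal C$. Indeed, one of the sequences
$(K^n(z))_{n\ge0}$ and $(K^{-n}(z))_{n\ge0}$ is non-decreasing. By
Lemma~\ref{lem:holder}~(c), it stays in $[z,D_k(z)]$, and its limit is a fixed
point of $K$.

Every cell contains two disjoint cells. Indeed, choose $j$ with
$D_j^3\le D_k$ by Lemma~\ref{lem:holder}~(b), and take $[z,D_j(z)]$ and
$[D_j^2(z),D_j^3(z)]$.

We thus obtain an infinite binary tree of nested cells. As $\mathcal C$ is
closed, the intersection of the cells along each branch meets $\mathcal C$.
Different branches give disjoint intersections, so $\mathcal C$ is
uncountable. If $f_0$ and $f_1$ are real-analytic, then so is
$f_0f_1-f_1f_0$, and this function must vanish identically.

(b) Suppose that $\mathcal C\ne\R$, and let $(p,r)$ be a component of
$\R\setminus\mathcal C$. Since $\mathcal F\subseteq\mathcal C$, it lies in a
component $\Omega$ of $\R\setminus\mathcal F$, on which we assume
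\eqref{eq:opposite}. We show in two steps that $(p,r)$ is a wandering interval
of a circle map to which Denjoy's theorem applies.

\underline{Step 1:} Let $z\in(p,r)$. The map $K$ preserves $(p,r)$ and has no
fixed point there. Hence $\inf_{n\in\Z}K^n(z)=p$ and $\sup_{n\in\Z}K^n(z)=r$.
Lemma~\ref{lem:holder}~(c) gives
\[
D_j^{-1}(z)\le p<r\le D_j(z)\qquad\text{for all }j\ge0.
\]
In particular, $p$ and $r$ are finite and belong to $\Omega\cap\mathcal C$.
Letting $z\searrow p$, we get $r\le D_j(p)$ for all $j$. By
Lemma~\ref{lem:holder}~(a),
\begin{equation}\label{eq:trapped}
(p,r)\subseteq[p,A_k(p))\qquad\text{for all }k\ge0.
\end{equation}

\underline{Step 2:} Let $T$ be the circle homeomorphism obtained by gluing at
$p$, as in Section~\ref{subsec:return}. By Lemma~\ref{lem:return}, a periodic
orbit of $T$ would visit every $I_k$, and so its period would be at least
$\min\{|u_k|,|v_k|\}$ for every $k$. These lengths tend to infinity, so $T$
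has no periodic points. On each of the arcs $[f_1(p),p]$ and $[p,f_0(p)]$, the
map $T$ is $C^2$ with positive derivative. By Proposition~\ref{prop:denjoy},
it is conjugate to an irrational rotation.

Consequently, there are $z\in(p,r)$ and $n\ge1$ with $T^n(z)\in(p,r)$. By
\eqref{eq:trapped}, both points lie in $I_k$ for every $k$. As $z>p$,
Lemma~\ref{lem:return} implies $n\ge|v_k|$ for every $k$. This contradicts
$|v_k|\to\infty$.
\end{proof}

\section{Lee--Yang zeros and the proof of Theorem~\ref{thm:ising}}
\label{sec:ising}

Set $c_i:=e^{-2J_i}\in(0,1)$ for $i\in\{0,1\}$. The M\"obius map
\[
H_i(\zeta):=\frac{\zeta+c_i}{1+c_i\zeta}
\]
preserves the unit disk and fixes $1$. Let $h_i\in\HH$ be the lift of its
restriction to the unit circle with $h_i(0)=0$, and let $F_t:=(h_0+t,h_1+t)$.
The following link between zeros and rotation numbers is standard, compare
\cite{BarGol01,DEF24}.

\begin{lem}\label{lem:zeros}
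For all $t\in[0,1]$, the limit $\nu(t)$ exists and equals $\rho_\alpha(F_t)$.
\end{lem}

\begin{proof}
Write $Z_N=Z_N^++Z_N^-$ according to the sign of $\sigma_N$. Then $Z_1^+=1$,
$Z_1^-=z$, and with $i=\omega_N$,
\[
Z_{N+1}^+=e^{J_i}(Z_N^++c_iZ_N^-),\qquad
Z_{N+1}^-=z\,e^{J_i}(c_iZ_N^++Z_N^-).
\]
For $z=e^{2\pi it}$, induction shows that $Z_N^+\ne0$ and
$Z_N^-/Z_N^+=e^{2\pi i x_N(t)}$, where
\[
x_1(t)=t,\qquad x_{N+1}(t)=h_{\omega_N}(x_N(t))+t.
\]
Hence $Z_N(e^{2\pi it})=0$ if and only if $x_N(t)\in\frac12+\Z$. The function
$x_N$ is continuous and strictly increasing, with $x_N(0)=0$ and $x_N(1)=N$.
This accounts for all $N$ zeros, and $\lfloor x_N(t)+\frac12\rfloor$ of them
have their parameter in $[0,t]$. Dividing by $N$ proves the claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ising}]
We have $h_i'(0)=(1-c_i)/(1+c_i)<1$. So, for small $\varepsilon>0$, the points
$\varepsilon$ and $-\varepsilon$ are an upper and a lower barrier of $F_0$ at
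level $0$. They remain barriers of $F_t$ for $|t|\le\delta$, if $\delta>0$ is
small. By \eqref{eq:sign} and \ref{rot2},
\[
\rho_\alpha(F_t)=0\ \text{ for }t\in[0,\delta],\qquad
\rho_\alpha(F_t)=1\ \text{ for }t\in[1-\delta,1].
\]
This is the gap for $\ell=0$.

Suppose that the two maps in $F_t$ commute, and let
$R(\zeta):=e^{2\pi it}\zeta$. Then $H_0RH_1=H_1RH_0$ as M\"obius maps. Since
$H_0$ and $H_1$ commute, this means that $R$ commutes with
\[
H_0H_1^{-1}(\zeta)=\frac{\zeta+c}{1+c\,\zeta},\qquad
c:=\frac{c_0-c_1}{1-c_0c_1}\ne0.
\]
Evaluating at $\zeta=0$ gives $c=e^{2\pi it}c$, that is, $t\in\Z$.

Thus $(F_t)_{t\in[\delta,1-\delta]}$ is a path of regular non-commuting pairs
along which the rotation number runs from $0$ to $1$. For $\ell\ne0$,
Theorem~\ref{thm:main} provides a plateau at $\ell\alpha\bmod1$. By
Lemma~\ref{lem:zeros}, this plateau is a gap with the required label.
\end{proof}

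\appendix
\renewcommand{\thesection}{\Roman{section}}

\section{A missing plateau for $C^1$ diffeomorphisms}\label{app:denjoy}

Fix $\alpha\in(0,1)\setminus\Q$ and set $\tau_0:=\alpha/(1-\alpha)$ and
$\tau_1:=-1$. Let $f_0\in\HH$ be the lift of a $C^1$ Denjoy counterexample
with rotation number $\tau_0$, see \cite[Sec.~I.2]{MelStr93}. There is a
continuous non-decreasing function $\varphi$ with $\varphi(x+1)=\varphi(x)+1$
and $\varphi\circ f_0=\varphi+\tau_0$, which is constant on some open interval
$W$. Choose a smooth diffeomorphism $h\in\HH$, $h\ne\id$, which is the
identity outside $W+\Z$, and set $f_1:=h-1$. Then
$\varphi\circ f_1=\varphi+\tau_1$. The maps $f_0$ and $f_1$ do not commute,
since $f_0(W)$ is disjoint from $W+\Z$.

For small $|t|$, the pair $F_t:=(f_0+t,f_1+t)$ is also non-commuting. Along an
orbit of $F_t$, write $y_n:=f_{\omega_n}(x_n)$. Then
\[
\varphi(x_{n+1})=\varphi(x_n)+\tau_{\omega_n}+g_n,\qquad
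g_n:=\varphi(y_n+t)-\varphi(y_n).
\]
Since $(1-\alpha)\tau_0+\alpha\tau_1=0$, the rotation number
$\rho_\alpha(F_t)$ is the limit of the averages of the $g_n$. In particular,
$\rho_\alpha(F_0)=0$.

Let $t>0$, so that $g_n\ge0$. If $g_n=0$, then $y_n$ lies in a fiber of
$\varphi$ of length at least $t$. Modulo $1$, there are only finitely many
such fibers, say $M$. While $g_n$ vanishes, $\varphi(y_n)\bmod 1$ advances by
the irrational number $\tau_0$ at each letter $0$ and stays fixed at each
letter $1$. Hence $g_n$ cannot vanish along a block of $\omega$ which contains
the letter $0$ more than $M$ times.

Choose $N$ such that every block of length $N$ has this property. There are
finitely many such blocks. For each of them, the sum of the $g_n$ is a
positive, continuous and periodic function of the initial point. These sums
are therefore bounded below by a positive constant, and
$\rho_\alpha(F_t)>0$. In the same way, $\rho_\alpha(F_t)<0$ for $t<0$. The
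rotation number thus crosses the value $0$ without a plateau.

\end{document}
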